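# The Worst-Case Communication Cost of Every Join Query

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the worst-case load of constant-round parallel join evaluation for every join query, when the input size N is at least a fixed, query-dependent power of the number of servers p. For tuple-based algorithms the load is Θ(N/p^{1/κ}), where κ is the reduced quasi vertex-cover number of Frisk, Fan and Koutris. They proved the upper bound up to polylogarithmic factors and conjectured a matching lower bound. We prove the lower bound, extend it (in bits) to algorithms with arbitrary messages, and remove the polylogarithmic factors from the upper bound. We also show that κ is the optimal exponent for joins in external memory.

The lower bound uses a partition-and-project argument, like those for the data access complexity of loop programs, applied to an iteration space built from flags of subspaces over finite fields.

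## 1. Introduction

### 1.1 Definitions

A *join query* is a hypergraph Q = (V,E) with k attributes and m nonempty edges that cover V. An *instance* I *of size N* gives, for each e ∈ E, a relation R_e of at most N tuples over the attributes e. Its result is

$$Q(I)=\{z:\ z|_e\in R_e\text{ for all }e\in E\}.$$

The query is fixed. The letters c and C, and all asymptotic notation, hide positive constants that depend only on Q. We write π_e for projection onto e.

For nonempty S ⊆ V, let E_S be the family of inclusion-maximal sets among the traces e∩S, e ∈ E. By linear programming duality, its fractional edge packing number equals its fractional vertex cover number:

$$\tau(S)=\max\Big\{\sum_{f\in E_S}u_f:\ u\ge0,\ \sum_{f\ni v}u_f\le1\ \ \forall v\in S\Big\}=\min\Big\{\sum_{v\in S}x_v:\ x\ge0,\ \sum_{v\in f}x_v\ge1\ \ \forall f\in E_S\Big\}.$$

The *reduced quasi vertex-cover number* [FFK26] is

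$$\kappa=\max_{\emptyset\ne S\subseteq V}\tau(S).$$

It satisfies 1 ≤ κ ≤ m. We write ρ* for the fractional edge cover number of Q.

**Massively parallel computation (MPC).** Each of p servers starts with O(N/p) tuples. The servers communicate in rounds, and local computation is free. Each result must be emitted by some server. The *load* is the largest number of words that a server receives in one round. The initial placement counts as round 0.

**External memory.** The input is on disk and the memory holds M words. One I/O moves a block of B words, and M is at least a sufficiently large constant times B. Emitting a result is free.

In either model, an algorithm is *tuple-based* if moving an input tuple costs at least one word, and a result z is emitted only where all its constituent tuples z|_e are present. Other computation and auxiliary messages are unrestricted.

### 1.2 Best previous results

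**Lower bounds.** Koutris, Beame and Suciu [KBS16] proved that constant-round algorithms need load Ω(N/p^{1/ρ*}) for every query. Up to polylogarithmic factors, this is tight for binary relations [KST22] and for acyclic queries [Hu21, HT24].

It is not tight in general. Hu [Hu21] and Hu and Tao [HT24] gave a query with ρ* = 2 on which tuple-based algorithms need load Ω(N/p^{1/3}). Hu also proved edge-packing bounds for a class of cyclic queries. Aamer, Hu and Ketsman [AHK26] obtained further bounds for degree-two queries, tight for some subclasses.

**Upper bounds.** Improving on earlier general algorithms such as PAC [AK25], Frisk, Fan and Koutris [FFK26] achieved load Õ(N/p^{1/κ}) for every query. They left a matching lower bound open and proposed an instance that they conjectured would give it.

**External memory.** Optimal bounds are known for Loomis–Whitney joins [HQT15], classes of acyclic joins [HY16], and subgraph enumeration [DT24]. The optimal exponent for general queries was open.

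### 1.3 New results

An *L-tile* is a set T ⊆ Q(I) with |π_e T| ≤ L for every e ∈ E. Put

$$\delta=\frac1{800\,m^3k^2}.$$

All lower bounds below assume that N is sufficiently large in terms of Q.

**Theorem 1 (tiles).** For every join query:

(a) There are an explicit instance I_N of size N and a nonempty set X ⊆ Q(I_N) such that, for all L, every L-tile T satisfies

$$|T\cap X|\le C\max\{(L/N)^\kappa,\ N^{-2\delta}\}\,|X|.$$

(b) For every instance I of size N and every integer 1 ≤ L ≤ N, the set Q(I) can be partitioned into O((N/L)^κ) L-tiles.

**Theorem 2 (MPC).** For every join query:

(a) If p ≤ N^δ, every tuple-based r-round algorithm has load Ω(N/(r p^{1/κ})) in every correct execution on I_N.

(b) Suppose κ > 1 and C ≤ p ≤ N^δ. Consider any randomized r-round algorithm, with arbitrary messages, that is correct with probability at least 2/3. If each server receives at most ℓ ≥ 1 bits per round, headers included, then ℓ = Ω(N/(r p^{1/κ})). Here the initial placement is not charged.

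(c) If p ≤ √N, there is an always-correct randomized tuple-based algorithm with O(1) rounds and expected load O(N/p^{1/κ}).

**Theorem 3 (external memory).** For every join query and all N ≥ M, there is a randomized tuple-based algorithm whose expected number of I/Os is

$$O\Big(\frac{N^\kappa}{M^{\kappa-1}B}\log_{M/B}\frac NB\Big).$$

If N^{1−δ/κ} ≤ M ≤ N, every tuple-based algorithm needs Ω(N^κ/(M^{κ−1}B)) I/Os in the worst case. If also B ≤ √M, the two bounds agree up to a constant factor.

The main contribution is Theorem 1(a) and the lower bounds it implies. Our instance is a new construction, and we make no claim about the one proposed in [FFK26]. The upper bounds build on ideas of that paper, but are proved here without using its results.

### 1.4 Method

Our argument resembles the method of Elango, Rastello, Pouchet, Ramanujam and Sadayappan [ERPRS15], which builds on [HK81, CDKSY13]. That method has three steps:

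1. Restrict attention to a well-structured part of the computation.
2. Cut an execution into segments with small input sets. Each direction of data reuse then gives a small projection of the segment.
3. Bound the size of a segment from its projections, using a Brascamp–Lieb inequality whose exponents come from a linear program.

In our setting the well-structured part is X, the segments are tiles, and the reuse directions are the fibres of the maps π_e. A loop program comes with its iteration space. For a join we must design one, subject to two competing requirements. The attributes should behave independently, so that a strong inequality holds. Yet all the relevant projections must have size about N.

Here is an example of the difficulty. Take attributes v_1,w_1,…,v_t,w_t with t ≥ 3. The edges are the t pairs {v_i,w_i} and all 2^t sets containing exactly one attribute from each pair. Then ρ* = 2 and τ(V) = t. A natural attempt gives each attribute √N values, makes the pair relations complete, and samples each other relation independently down to N tuples. Its expected number of results is N^{t+2^t(1−t/2)}, which tends to zero. Theorem 2 nevertheless gives load Ω(N/p^{1/t}) for this query.

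Our construction starts from a pattern used in secret sharing [ISN87]: for each edge f, give one random value to all attributes outside f. In an antichain of edges, each relation misses exactly one of these values, so the relations have equal sizes. However, an algorithm can hash on a shared value and split many relations at once.

We therefore replace the copies of each value by *nested subspaces*. When counting tuples, nested subspaces act almost like copies of one value. Against any partition into few parts, they act almost independently. This is an instance of mutual information that cannot be extracted as common information [GK73, Muc98, Rom00].

## 2. A Brascamp–Lieb inequality for nearly independent variables

Let Y_1,…,Y_s be random variables with finite ranges. Write Y_J = (Y_j)_{j∈J} and Y_{<i} = (Y_1,…,Y_{i−1}). Call the sequence *γ-independent* if

$$\mathbb E\,\big|\,\mathbb E[g\mid Y_{<i}]-\mathbb E[g\mid Y_J]\,\big|\le\gamma \tag{1}$$

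for every i, every J ⊆ {1,…,i−1}, and every [0,1]-valued function g of (Y_J,Y_i).

This is an ordered variant of the ε-product spaces of [GLL22]. The next lemma is a robust form of Finner's inequality [Fin92]. For disjoint index sets it is analogous to the mixing lemmas of [DD19].

**Lemma 4.** Let Y_1,…,Y_s be γ-independent, and let 0 < α ≤ 1. For each f in a finite set F, let J_f ⊆ {1,…,s}, and let 𝓔_f be an event determined by Y_{J_f} with Pr[𝓔_f] ≤ α. Suppose that u_f ≥ 0 and Σ_{f: i∈J_f} u_f ≤ 1 for every i. Then

$$\Pr\Big[\bigcap_f\mathcal E_f\Big]\le(2\alpha)^{\sum_fu_f}+\frac{s\gamma}{\alpha}.$$

*Proof.* Let φ_f equal 1 on 𝓔_f and α elsewhere. For 0 ≤ i ≤ s define

$$g_{f,i}=\mathbb E[\varphi_f\mid Y_{J_f\cap\{1,\dots,i\}}]\in[\alpha,1],\qquad \Phi_i=\mathbb E\prod_f g_{f,i}^{\,u_f}.$$

Then Φ_s ≥ Pr[∩𝓔_f] and Φ_0 ≤ (2α)^{Σu_f}. It suffices to prove Φ_i ≤ Φ_{i−1} + γ/α.

Let F_i = {f : i ∈ J_f}. For f ∉ F_i we have g_{f,i} = g_{f,i−1}, which is determined by Y_{<i}. For f ∈ F_i put ĝ_f = E[g_{f,i} | Y_{<i}] ∈ [α,1]. The weights in F_i sum to at most 1, so Hölder's inequality, applied conditionally on Y_{<i}, gives

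$$\Phi_i\le\mathbb E\Big[\prod_{f\notin F_i}g_{f,i-1}^{\,u_f}\prod_{f\in F_i}\hat g_f^{\,u_f}\Big].$$

For f ∈ F_i, apply (1) with g = g_{f,i} and J = J_f∩{1,…,i−1}. By the tower property, it gives E|ĝ_f − g_{f,i−1}| ≤ γ.

On [α,1], the map t ↦ t^{u_f} is (u_f/α)-Lipschitz, and all factors in the product lie in [0,1]. Replacing the ĝ_f by g_{f,i−1} one at a time therefore changes the expectation by at most Σ_{f∈F_i} u_f γ/α ≤ γ/α. After all replacements, the expectation is Φ_{i−1}. ∎

## 3. The hard instance

### 3.1 Random flags are nearly independent

We first prove a classical eigenvalue bound for inclusion graphs of subspaces.

**Lemma 5.** Let A ⊂ A′ be a uniformly random pair of nested subspaces of 𝔽_q^n, of dimensions d and d+1. For every real function g,

$$\operatorname{Var}\big(\mathbb E[g(A')\mid A]\big)\le q^{-1}\operatorname{Var}\big(g(A')\big).$$

*Proof.* Write [j] = (q^j−1)/(q−1), so that q[j] = [j+1]−1. Let K_d be the 0/1 inclusion matrix whose rows are the d-spaces and whose columns are the (d+1)-spaces. Its row sums are [n−d] and its column sums are [d+1].

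Hence its largest squared singular value is [n−d][d+1], attained on constant vectors. Let θ_d be its second largest squared singular value, taken to be zero if K_d has rank one. The inequality then holds with θ_d/([n−d][d+1]) in place of q^{−1}.

Two distinct d-spaces lie in a common (d+1)-space exactly when they contain a common (d−1)-space. In that case both spaces are unique. Therefore, for 1 ≤ d ≤ n−1,

$$K_dK_d^{\mathsf T}=K_{d-1}^{\mathsf T}K_{d-1}+([n-d]-[d])\,\mathrm{Id}.$$

So θ_d = θ_{d−1} + [n−d] − [d], with θ_0 = 0. Induction gives θ_d = q[d][n−d−1]. Since [d] ≤ [d+1]/q and [n−d−1] ≤ [n−d]/q, the ratio above is at most 1/q. ∎

A *consecutive flag* is a chain of subspaces in which the dimension increases by one at each step.

**Lemma 6.** Take independent, uniformly random consecutive flags of prescribed dimensions, each over a field with at least q_0 elements. List their subspaces flag by flag, in increasing dimension within each flag. The resulting sequence is q_0^{−1/2}-independent.

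*Proof.* Fix i, J and g as in (1). If Y_i is the first member of its flag, it is independent of Y_{<i}, and the left side of (1) is zero.

Otherwise, given Y_{<i}, the space Y_i is uniform among the superspaces of Y_{i−1} of one higher dimension. If i−1 ∈ J, the same is true given Y_J, and the left side of (1) is again zero.

Suppose i−1 ∉ J, and condition on a value of Y_J. Let A_0 be the largest member of the current flag whose index lies in J, or the zero space if there is none. Under this conditioning, Y_{i−1}/A_0 ⊂ Y_i/A_0 is a uniform nested pair in the quotient space. Moreover, g is now a function of Y_i alone, and E[g | Y_{<i}] is its conditional expectation given Y_{i−1}.

By Lemma 5, the conditional variance of E[g | Y_{<i}] is at most 1/q_0. Its conditional mean is E[g | Y_J]. Cauchy–Schwarz and averaging over Y_J give (1). ∎

### 3.2 Construction

We shall define a set X of tuples over V and let I_N consist of the relations R_e = π_e X. Thus X ⊆ Q(I_N). Any further results of the join play no role.

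If κ = 1, let one attribute take N values on X and keep the others constant. An L-tile contains at most L points of X, which proves Theorem 1(a) in this case.

Now assume κ > 1. Choose S with τ(S) = κ, and put F = E_S and μ = |F|. The family F is an antichain with 2 ≤ μ ≤ m. Set

$$b=8mk.$$

For each f ∈ F, we will choose a prime q_f below. Order the attributes of S∖f arbitrarily. Independently for each f, sample a uniform consecutive flag

$$(Y_{f,v})_{v\in S\setminus f}\quad\text{in }\mathbb F_{q_f}^{\,2b},\qquad\text{with dimensions } b,\ b+1,\ \dots,\ b+|S\setminus f|-1 .$$

Give each attribute v ∈ S the value

$$z_v=(Y_{f,v})_{f\in F:\ v\notin f}.$$

Give all attributes outside S a fixed constant value. Let X be the set of all tuples z that can arise.

The tuple z determines all the flags, so z is uniform on X. A subflag of a uniform flag is uniform. Consequently, every projection z|_e is uniform on π_e X.

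### 3.3 Balancing the relation sizes

**Lemma 7.** There is a constant C_0 such that, for N ≥ C_0, the primes can be chosen to satisfy

$$N/C_0\le|\pi_eX|\le N\quad(e\in F),\qquad q_f\ge(N/C_0)^{1/(96m^3k^2)}\quad(f\in F).$$

*Proof.* The number of d-dimensional subspaces of 𝔽_q^n lies between q^{d(n−d)} and 4q^{d(n−d)}. This follows from the product formula for Gaussian binomial coefficients and the bound ∏_{i≥1}(1−2^{−i})^{−1} < 4.

Hence the number of flags in 𝔽_q^{2b} with dimensions d_1 < … < d_t lies between q^h and 4^t q^h, where

$$h=d_1(2b-d_1)+\sum_{i=2}^t(d_i-d_{i-1})(2b-d_i).$$

Suppose all d_i lie in [b,b+k−1]. Then the first term lies in [b²−k², b²], and the sum lies in [0,kb]. So |h−b²| ≤ kb.

For e,f ∈ F, the projection z|_e records exactly those members of flag f that are indexed by e∖f. Because F is an antichain, this index set is empty if and only if e = f. Therefore

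$$\prod_fq_f^{H_{ef}}\le|\pi_eX|\le4^{mk}\prod_fq_f^{H_{ef}}. \tag{2}$$

Here the matrix H does not depend on the primes, H_{ee} = 0, and |H_{ef}−b²| ≤ kb for e ≠ f.

We next find a positive solution of Hy = **1**. Let Λ be the μ×μ matrix with zero diagonal and all other entries 1. In the maximum-row-sum norm,

$$H=b^2(\Lambda+\Delta),\qquad\|\Delta\|\le mk/b=1/8 .$$

We have Λ^{−1} = **11**^T/(μ−1) − Id. Thus ‖Λ^{−1}‖ ≤ 2 and Λ^{−1}**1** = **1**/(μ−1). Since ‖Λ^{−1}Δ‖ ≤ 1/4, the vector

$$y=\frac1{(\mu-1)b^2}\,(\mathrm{Id}+\Lambda^{-1}\Delta)^{-1}\mathbf 1$$

is well defined and solves Hy = **1**. By the Neumann series, every coordinate of (Id+Λ^{−1}Δ)^{−1}**1** is within 1/3 of 1. Hence

$$y_f\ge\frac{2}{3mb^2}=\frac1{96m^3k^2}.$$

Let C_0 = 4^{mk}·2^{2mb²}. By Bertrand's postulate, choose a prime q_f between (N/C_0)^{y_f} and twice that number. Substituting in (2), and using Hy = **1** and H_{ef} ≤ 2b², gives N/C_0 ≤ |π_e X| ≤ N. ∎

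### 3.4 Proof of Theorem 1(a)

For every original edge e ∈ E, the trace e∩S lies in a member of F, and the attributes outside S are constant. So |R_e| ≤ N, and I_N has size N.

List the subspaces Y_{f,v} as in Lemma 6. There are s ≤ mk of them. By Lemmas 6 and 7, they are γ-independent with

$$\gamma\le(N/C_0)^{-1/(192m^3k^2)}\le CN^{-4\delta}.$$

For e ∈ F, let J_e index the subspaces Y_{f,v} with v ∈ e. Let u be an optimal fractional edge packing of F, so that Σu_e = κ. The index of Y_{f,v} lies in J_e exactly when v ∈ e. Hence u satisfies the weight condition of Lemma 4.

Let T be an L-tile. For e ∈ F, let 𝓔_e be the event that z|_e ∈ π_e T. Each e ∈ F is contained in an original edge, so |π_e T| ≤ L. Uniformity then gives Pr[𝓔_e] ≤ C_0L/N.

If C_0L/N > 1, the claimed bound is trivial. Otherwise, apply Lemma 4 with α = max{C_0L/N, N^{−2δ/κ}}. Since α ≥ N^{−2δ},

$$\frac{|T\cap X|}{|X|}\le\Pr\Big[\bigcap_{e\in F}\mathcal E_e\Big]\le(2\alpha)^\kappa+CN^{-2\delta}\le C'\max\{(L/N)^\kappa,N^{-2\delta}\}.\qquad∎$$

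## 4. Communication lower bounds

Theorem 1(a) has the following consequence when p ≤ N^δ and N is large:

> (∗) If p L-tiles cover at least a 2^{−m−1} fraction of X, then L ≥ cN/p^{1/κ}.

Indeed, such a cover gives 2^{−m−1} ≤ Cp·max{(L/N)^κ, N^{−2δ}}, and CpN^{−2δ} ≤ CN^{−δ} tends to zero.

### Proof of Theorem 2(a)

With load ℓ, a server holds at most (r+1)ℓ input tuples over the whole execution. The results it emits therefore form an (r+1)ℓ-tile. These p tiles cover X, so (∗) applies. ∎

### Proof of Theorem 2(b)

We use a random subinstance, as in [KBS16]. For each f ∈ F, choose one original edge whose trace on S is f, and let E* be the set of chosen edges. Form I′ from I_N by deleting each tuple of each R_e with e ∈ E* independently with probability 1/2.

*Many results survive.* Each z ∈ X lies in Q(I′) with probability 2^{−μ}. The survival events of two points are independent unless the points agree on an edge of E*. By uniformity and Lemma 7, at most an mC_0/N fraction of ordered pairs agree in this way. Chebyshev's inequality gives

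$$|X\cap Q(I')|\ge2^{-m-1}|X| \tag{3}$$

with probability 1−O(1/N).

*Each server has few possible views.* Spread the tuples of I_N evenly over the servers, and leave the surviving tuples in place. By averaging, fix the algorithm's coins so that it is correct with probability at least 2/3 over I′.

A server's output is determined by its *view*: which of its own tuples survived, and the bits it received. Each server has at most 2^t views, where

$$t=\lceil mN/p\rceil+r(\ell+1).$$

*A correct output is a small tile.* Put L = t + log₂(100p). For a given server and view, let T be the corresponding output intersected with X. This is a fixed set. If |π_e T| > L for some e ∈ E*, then Pr[T ⊆ Q(I′)] ≤ 2^{−L}.

Take a union bound over the at most p2^t pairs of a server and a view. With probability at least 0.99, every such T contained in Q(I′) satisfies |π_e T| ≤ L for all e ∈ E*. Such a set is an L-tile, because on X the projection to any edge is a function of the projection to some edge of E*.

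Thus, with positive probability, the algorithm is correct, (3) holds, and each server's output within X is an L-tile. By (∗), L ≥ cN/p^{1/κ}.

Since κ > 1, the quantity ⌈mN/p⌉ + log₂(100p) is at most half of this bound once p and N exceed suitable constants. So r(ℓ+1) = Ω(N/p^{1/κ}). ∎

### Proof of the lower bound in Theorem 3

Cut an execution on I_N into h segments of ⌈M/B⌉ I/Os each, with the last one possibly shorter. At most 3M input tuples are present in memory during a segment. The results emitted in a segment therefore form a 3M-tile.

Since (M/N)^κ ≥ N^{−δ}, Theorem 1(a) gives h ≥ c(N/M)^κ. The execution makes at least (h−1)M/B I/Os. It also makes Ω(N/B) = Ω(M/B) I/Os, because every input tuple occurs in a result and must be read. Together these give Ω(hM/B) = Ω(N^κ/(M^{κ−1}B)). ∎

## 5. Matching upper bounds

We use HyperCube hashing [AU11, BKS14]. As in [FFK26], it is guided by vertex covers of reduced hypergraphs. To avoid logarithmic losses, we treat each heavy value at its own scale and charge its cost to its degree. Overfull hash cells are controlled by a moment bound.

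### 5.1 A recursive partition

Fix an integer 1 ≤ L ≤ N. A *subproblem* consists of:

- a set S ⊆ V of active attributes;
- fixed values for the attributes in V∖S;
- at most m relations over subsets of S, whose maximal schemas are the members of E_S. We set E_∅ = {∅}.

Its *result* is the join of its relations, extended by the fixed values. Its *size* n is its largest relation size, and its *weight* is (1+n/L)^κ. The root subproblem is the input.

A subproblem with n ≤ L is a *leaf*. In particular, every subproblem with S = ∅ is a leaf. The result of a leaf is an L-tile, because each trace e∩S is contained in one of its schemas.

For a subproblem that is not a leaf, put λ = n/L > 1 and perform four steps.

**Step 1: reduce.** Whenever one relation's schema is contained in another's, filter the second relation by a semijoin with the first, and discard the first. This preserves the result. It leaves one relation P_f for each f ∈ E_S, with |P_f| ≤ n.

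**Step 2: form jobs.** Fix an optimal fractional vertex cover x of E_S. Write x(U) = Σ_{v∈U} x_v and S_+ = {v : x_v > 0}. Thus x(S) ≤ κ, and x(f) ≥ 1 for all f ∈ E_S.

A *key* is a triple (f,U,a) with ∅ ≠ U ⊆ f∩S_+ and a ∈ π_U P_f. Its *degree* d is the number of tuples of P_f that extend a. Its *scale* is

$$\sigma=(n/d)^{1/x(U)}\ge1 .$$

A key is *heavy* if σ < λ. List the heavy keys as (f_j,U_j,a_j), for j = 1,…,h, in nondecreasing order of their scales σ_j. Also put U_{h+1} = ∅ and σ_{h+1} = λ, and let a_{h+1} be the empty tuple.

For a heavy key, σ_j^{−x(U_j)} is its degree divided by n. For each pair (f,U), the degrees sum to at most n. Hence

$$\sum_{j=1}^{h+1}\sigma_j^{-x(U_j)}\le1+m2^k. \tag{4}$$

The *rank* of t ∈ P_f is the least j ≤ h with f_j = f and t|_{U_j} = a_j. If there is no such j, the rank is h+1. For 1 ≤ j ≤ h+1, *job j* consists of the relations

$$P_f^j=\{t\in P_f:\ \operatorname{rank}(t)\ge j,\ \ t\text{ agrees with }a_j\text{ on }f\cap U_j\}.$$

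A result z of the subproblem belongs to the join of job j exactly when j = min_f rank(z|_f). So the jobs partition the result.

For every D ⊆ f∩S_+ and every tuple a over D, we have

$$|\{t\in P^j_f:\ t|_D=a\}|\le n\,\sigma_j^{-x(D)}. \tag{5}$$

This is trivial if D is empty or the left side is zero. Otherwise, the key (f,D,a) either is not heavy or has index at least j. In both cases its scale is at least σ_j, which gives (5).

**Step 3: hash.** In job j, for each v ∈ S_+∖U_j, let β_v be the least power of two that is at least σ_j^{x_v}. Assign each value of v to one of β_v buckets uniformly at random, independently over values and attributes.

A *cell* chooses one bucket for each such v. It contains those tuples of each P_f^j whose hashed values lie in the chosen buckets. The cells partition the job's result, and their number is at most

$$2^k\sigma_j^{\kappa-x(U_j)}. \tag{6}$$

**Step 4: create children.** For j ≤ h, each cell becomes one child, in which the attributes U_j are fixed to a_j and projected away. Its maximal schemas are the members of E_{S∖U_j}.

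For j = h+1, consider a cell whose largest relation has Z tuples. Cut each of its relations into ⌊Z/L⌋+1 blocks of at most L tuples, allowing empty blocks. Create one leaf for each choice of one block per relation.

The children partition the result of their parent. Each non-leaf child has fewer active attributes than its parent, so the recursion has depth at most k.

### 5.2 The expected weight

**Lemma 8.** The expected total weight of the children of a non-leaf subproblem is O(λ^κ).

*Proof.* Fix a job j and one of its cells, and write σ = σ_j. Let Z_f be the number of tuples of P_f^j in the cell. We first show that

$$\mathbb E\,Z_f^{\,m}\le(m^kn/\sigma)^m. \tag{7}$$

The left side is the sum, over sequences t_1,…,t_m in P_f^j, of the probability that all of them lie in the cell. Let G = (f∩S_+)∖U_j be the set of hashed attributes of f.

Fix t_1,…,t_i with 0 ≤ i < m, and condition on their lying in the cell. Classify a further tuple t by the set D ⊆ G of attributes on which it repeats a value used by t_1,…,t_i. For a given D:

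- There are at most i^{|D|} choices for t|_D, with 0⁰ = 1.
- For each choice, (5) applied to D∪(f∩U_j) allows at most nσ^{−x(D)−x(f∩U_j)} tuples t.
- Each such t lies in the cell with conditional probability at most σ^{−x(G∖D)}.

Since x(G) + x(f∩U_j) = x(f) ≥ 1, the conditional probabilities sum to at most

$$\sum_{D\subseteq G}i^{|D|}\,n\sigma^{-x(f)}\le m^kn/\sigma .$$

Applying this for i = 0,…,m−1 proves (7).

Let Z = max_f Z_f. By (7), Minkowski's inequality and σ ≤ λ,

$$\big(\mathbb E(1+Z/L)^m\big)^{1/m}\le C\lambda/\sigma .$$

For j ≤ h, the cell yields one child. Because κ ≤ m, its expected weight is O((λ/σ)^κ).

For j = h+1 we have σ = λ. The cell yields at most (1+Z/L)^m leaves, each of weight at most 2^κ. Their expected total weight is O(1), which is again O((λ/σ)^κ).

Summing over cells and jobs with (6) and (4), the expected total weight is at most

$$C\sum_{j=1}^{h+1}\sigma_j^{\kappa-x(U_j)}(\lambda/\sigma_j)^\kappa=C\lambda^\kappa\sum_{j=1}^{h+1}\sigma_j^{-x(U_j)}=O(\lambda^\kappa).\qquad∎$$

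Let W be the total weight of all subproblems in the recursion, using fresh randomness at each level. A parent has weight at least λ^κ, and the depth is at most k. So Lemma 8 gives

$$\mathbb E\,W=O((N/L)^\kappa). \tag{8}$$

There are at most W leaves, and their results are L-tiles that partition Q(I). Some outcome has W ≤ E W. This proves **Theorem 1(b)**. ∎

We also need a crude bound that holds for every outcome. By (4), a subproblem has O(λ^κ) jobs, and by (6) each job has O(λ^κ) cells. A cell yields at most (1+λ)^m children, and sizes never increase. Hence

$$W\le(2N/L)^{O(1)}. \tag{9}$$

### 5.3 Implementation

We process all subproblems at one level together, using three operations on arrays of constant-size records:

- sorting;
- segmented prefix scans;
- *expansion*, which replaces each record by a specified number of numbered copies.

Suppose the input and output arrays have length O(A). In the MPC model with A ≥ p², each operation takes O(1) rounds and load O(A/p). For sorting this is Goodrich's theorem [Goo99]. For a scan, each server broadcasts one summary. For expansion, a scan assigns each record an interval of output positions, and the record is sent to the servers that own those positions.

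In external memory with A ≥ M, sorting takes O((A/B) log_{M/B}(A/B)) I/Os [AV88]. Scans and expansions take O(A/B) I/Os.

Each level of the recursion needs O(1) of these operations, as follows.

*Steps 1 and 2.* Semijoins, degrees, the order of the heavy keys, and ranks are all computed by sorts and scans.

*Hash values.* For each subproblem, attribute and value, draw O(log N) random bits and copy them to the tuples containing that value. Their leading bits give the bucket in every job. This is allowed because Lemma 8 does not use independence between jobs.

*Step 3.* For each relation P_f and each key type (f′,U), sort the jobs of that type by the pair (a_j|_{f∩U}, j). The jobs containing a given t ∈ P_f then form an interval of this list: those that agree with t and have j ≤ rank(t). Sorting the tuples into the list locates these intervals. Job h+1 is treated as a type of its own. An expansion followed by a sort and a scan produces all (tuple, job) pairs. A second expansion produces all (tuple, cell) pairs.

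*Step 4.* A sort and scans number the tuples in each cell and compute Z. A final expansion creates the block combinations.

Every intermediate pair contributes at least one tuple to a child, and every job yields at least one child. A subproblem of weight w has at most mLw tuples. So every array has length O(LW).

Each record carries the input tuple from which it came. In a semijoin, it also acquires the input tuples carried by its partner. A record thus carries at most m input tuples, and a leaf contains all constituents of each of its results. Evaluating the leaves locally is therefore tuple-based and emits every result exactly once.

**Proof of Theorem 2(c).** Take L = ⌈N/p^{1/κ}⌉, which is at least p. Take A = L·max{W,p}, which is at least p². Build the leaves as above and give each server at most ⌈W/p⌉ of them. This takes O(1) rounds and load O(L(1+W/p)). By (8), E W = O(p), so the expected load is O(L). ∎

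**Proof of the upper bound in Theorem 3.** Take L = Θ(M) small enough that a leaf fits in memory. By (9), the logarithm in the sorting cost is always O(log_{M/B}(N/B)). Building and reading the leaves therefore takes O((WM/B) log_{M/B}(N/B)) I/Os. Taking expectations with (8) gives the bound. If M ≥ N^{1−δ/κ} and B ≤ √M, the logarithm is O(1). ∎

## 6. Scope of the results

For every query and all p ≤ N^δ, the optimal worst-case expected load of constant-round tuple-based algorithms is Θ(N/p^{1/κ}). In external memory, κ is the least exponent ξ for which a tuple-based algorithm can achieve Õ(N^ξ/(M^{ξ−1}B)) I/Os for all N ≥ M.

Two limitations remain.

First, for unrestricted algorithms the lower bound counts bits, while the upper bound counts words. The exponent of p is determined, but the bounds differ by the word length O(log N).

Second, the lower bounds hold in a query-dependent polynomial range, and we have not optimized δ. Some restriction is necessary. Since |Q(I)| ≤ N^{ρ*} [AGM13], N^{ρ*} tiles always suffice. So when κ > ρ*, the quantity (N/L)^κ cannot be a lower bound for all L. We do not determine the full trade-off for small L.
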